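\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\LL{{\mathbb L}}
\def\EE{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\sA{{\mathcal A}}
\def\sB{{\mathcal B}}
\def\sC{{\mathcal C}}
\def\sD{{\mathcal D}}
\def\sJ{{\mathcal J}}
\def\sL{{\mathcal L}}
\def\sO{{\mathcal O}}
\def\sR{{\mathcal R}}
\def\sS{{\mathcal S}}
\def\sU{{\mathcal U}}
\def\sV{{\mathcal V}}
\def\om{\omega}
\def\s{\sigma}
\def\l{\lambda}
\def\g{\gamma}
\def\eps{\epsilon}
\def\De{\Delta}
\def\La{\Lambda}
\def\oo{\infty}
\def\sm{\setminus}
\def\var{\operatorname{var}}
\def\cov{\operatorname{cov}}
\def\bone{{\mathbf 1}}

\begin{document}
\title{Tri-critical points of the planar\\ Blume--Capel--Potts model}
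\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Blume--Capel--Potts model is a $q$-state Potts model with annealed
vacancies. On the square lattice with $q\le 4$, its transition is
predicted to remain of second order while vacancies are rare, and to
become of first order at a tri-critical point. We prove, for every real
$q\in(1,4]$ and sufficiently weak dilution, that the associated
diluted-random-cluster model has a unique translation-invariant Gibbs
measure and a continuously differentiable pressure. It follows for
$q=3$ and $q=4$ that the phase boundary contains a point at which the
order of the transition changes. The main tool is a variance inequality
for loop models with loop weight in $(1,2]$. It uses neither positive
association, self-duality, nor integrability.

\medskip\noindent
{\bf Keywords} Blume--Capel model, Potts lattice gas, random-cluster
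model, loop model, tri-critical point.

\medskip\noindent
{\bf Mathematics Subject Classification} 82B20, 82B26, 60K35.
\end{abstract}

\section{Introduction}
The order of the phase transition of the $q$-state Potts model on the
square lattice depends on $q$. The transition is continuous when
$q\le4$, and discontinuous when $q>4$; see \cite{DST,DGHMT}. The
accepted physical explanation, given in 1979 by Nienhuis, Berker,
Riedel, and Schick \cite{NBRS}, passes through a larger model in which
vertices may be vacant. On a finite graph $G=(V,E)$, this model has
configuration space $\{0,1,\dots,q\}^V$ and probability measure
\be\label{bcp}
\pi(\s)\propto\exp\Bigl[-2\alpha K|E_\s|+2K\sum_{e\in E}\delta_e(\s)
+\De\sum_{x\in V}\delta_{\s_x,0}\Bigr].
\ee
Here $E_\s$ is the set of edges whose endvertices both have non-zero
spin, and $\delta_e(\s)$ indicates that the two spins of $e$ are equal
and non-zero. The parameters are $K>0$ and $\De\in\RR$, and $\alpha<1$
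is a fixed constant. The choice $\alpha=0$ gives the usual annealed
site-diluted Potts model. The choice $\alpha=\frac12$ gives the
Blume--Capel--Potts (BCP) model of Graham and Grimmett \cite{GG}, which
for $q=2$ is the Blume--Capel model. We use the name BCP for all
$\alpha<1$. The Potts model is recovered as $\De\to-\oo$.

According to \cite{NBRS}, when $q\le4$ the transition stays of second
order until the density of vacancies reaches a positive threshold, the
`tri-critical point', and is of first order thereafter. The existence of
a first-order regime follows from Pirogov--Sinai theory. The difficulty
is to show that the second-order regime survives some positive density
of vacancies.

For the Blume--Capel model this was achieved by Gunaratnam, Krachun, and
Panagiotis \cite{GKP}. They combined the diluted-random-cluster (DRC)
representation of \cite{GG} with a mapping to an Ising model and a
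Lee--Yang theorem, both particular to $q=2$. The cases $q=3,4$ have
remained open. The proofs of continuity for the pure model rely on a
parafermionic observable \cite{DST} or on the six-vertex model
\cite{GL}, in each case at the self-dual point, and vacancies destroy
these structures. The stochastic orderings of vertex-measures in
\cite{GG} require $q\le2$.

We shall prove that, for every real $q\in(1,4]$, \emph{the weakly
diluted model has no first-order transition}. More precisely, the DRC
model has exactly one translation-invariant Gibbs measure, its pressure
is continuously differentiable, and the size of its interfaces is
unbounded near the transition (Theorem \ref{main}). We deduce that
\emph{the three- and four-state BCP models have a tri-critical point},
meaning a point of the phase boundary that is a limit both of
first-order transitions and of transitions that are not of first order
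(Theorem \ref{tri}). The order of a transition is understood throughout
in the thermodynamic sense. We do not prove that the tri-critical point
is unique, nor that the magnetization vanishes on the second-order part
of the boundary.

The proof works in the loop representation of \cite{BKW}, in which each
loop has weight $n=\sqrt q$. A weak field of `sources' cuts long loops
into strands. We show that these strands fluctuate not much more than
independent ones would, which is incompatible with phase coexistence.
The inequality is proved by following one strand at a time, while
maintaining that a certain quadratic form has at most one positive
eigenvalue. The hypothesis $q\le4$ is what permits the passage from one
strand to the next.

Two ideas are borrowed. The first is that a sum of two quadratic forms,
each with one positive eigenvalue, has the same property if the forms
share a suitable row. It comes from the theory of log-concave and
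Lorentzian polynomials \cite{ALOV,BH}. The second, the use of small
interactions to imitate a given affine function of the equilibrium
states, is in the spirit of Israel \cite{Is}.

Among other earlier results, the closest concern a self-dual dilute
Potts model on the triangular lattice, with a hard constraint and a
three-body interaction, that is equivalent to the loop $O(n)$ model.
Both regimes are known to occur there, by arguments using its symmetry
and positive association; see \cite{DGPS,GL}. First-order transitions
and intermediate phases of diluted Potts models are studied in
\cite{CKS,EIT}. Wu and Yang \cite{WY} have recently proved continuity
for the undiluted random-cluster model with $1<q<2$ in three and more
dimensions, by a different inductive inequality.

The measures are defined in Section \ref{measures}, and the loop model
with sources in Section \ref{sources}. The variance inequality occupies
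Section \ref{variance}. It is applied to infinite-volume measures in
Section \ref{infinite}, and the phase diagram is treated in Section
\ref{diagram}.

\section{Notation}\label{notation}
All graphs are simple. An edge \emph{touches} a set of vertices if it
has an endvertex in that set. For $\om\in\{0,1\}^E$, an edge $e$ is
\emph{open} if $\om_e=1$ and \emph{closed} otherwise. We write
$\eta(\om)$ for the set of open edges, and $k(\om)$ for the number of
open clusters, isolated vertices included. The square lattice is
$\LL^2$, and $\La_N$ is its subgraph induced by $[-N,N]^2$. A function
is \emph{local} if it depends on finitely many coordinates.

A \emph{dart} is an oriented edge $d=(x,x')$. It is \emph{based} at $x$,
and its reverse is $\bar d=(x',x)$. Suppose that the darts based at each
vertex are cyclically ordered (anticlockwise, for a plane graph), and
let $\nu(d)$ follow $d$ in this order. Given $\om$, the \emph{successor}
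of $d$ is $\nu(d)$ if the edge of $d$ is closed, and $\nu(\bar d)$ if it
is open. This defines a permutation of the darts. Changing the state of
the edge of $d$ exchanges the successors of $d$ and $\bar d$, and has no
other effect.

On $\La_N$ or $\LL^2$, the orbits of this permutation are the usual
\emph{loops} separating open clusters from dual clusters. By Euler's
formula, the number of loops on $\La_N$ is
\be\label{euler}
2k(\om)+|\eta(\om)|-|\La_N|,
\ee
where $|\La_N|$ is the number of vertices.

We use the same symbol for a quadratic form $H(f)$ and for its symmetric
bilinear form $H(f,g)$.

\section{The diluted measures}\label{measures}
A DRC configuration on $G=(V,E)$ is a pair
$(\psi,\om)\in\{0,1\}^V\times\{0,1\}^E$ such that no open edge touches
the set $B=\{x:\psi_x=0\}$. Vertices of $B$ are \emph{vacant}, and the
others are \emph{occupied}. Put
\be\label{param}
p=1-e^{-2K},\qquad \frac a{1-a}=e^{-\De},\qquad r=(1-p)^\alpha,\qquad
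v=\frac p{1-p}.
\ee
On writing $e^{2K\delta_e}=1+v\delta_e$ in \eqref{bcp} and summing over
spins, as in \cite[Section 3]{GG}, one obtains the DRC measure
\[
\phi(\psi,\om)\propto r^{|E_\psi|}\,q^{k(\om)-|B|}
\Bigl(\frac a{1-a}\Bigr)^{|V|-|B|}v^{|\eta(\om)|},
\]
where $E_\psi$ is the set of edges with both endvertices occupied. We
allow any real $q>1$, and regard $a,p\in(0,1)$ and $r>0$ as independent
parameters. The model of \cite{GG} has $r=\sqrt{1-p}$.

Let $e(B)$ be the number of edges with both endvertices in $B$. If all
degrees equal four, then $|E_\psi|=|E|-4|B|+e(B)$, and the above weight
is proportional to
\be\label{drc}
\zeta^{|B|}\,r^{e(B)}\,v^{|\eta(\om)|}\,q^{k(\om)},\qquad
\zeta=\frac{1-a}{aqr^4}.
\ee
For $\La=\La_N$, let $\phi_\La$ be the probability measure with weights
\eqref{drc}, and $Z_\La$ its normalizing constant. The \emph{pressure}
$\lim_N|\La|^{-1}\log Z_\La$ exists by the usual subadditivity argument.
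Under \eqref{param}, the pressure of the BCP model is obtained from it
by adding $2\log r$.

The \emph{region} of a finite set $X\subset\ZZ^2$ comprises the vertices
of $X$ and the edges touching $X$. If two configurations on $\LL^2$
agree off such a region, the ratio of their weights \eqref{drc} is well
defined. A probability measure is a \emph{DLR measure} if its
conditional law on every region, given the rest, is proportional to
these weights. We write $\sR$ for the convex set of
translation-invariant DLR measures. By the Burton--Keane theorem
\cite{BK}, a translation-invariant measure whose conditional edge
probabilities are bounded away from $0$ and $1$ has almost surely at
most one infinite open cluster, and at most one infinite dual cluster.
This applies to every member of $\sR$.

\section{A loop model with sources}\label{sources}
In this section and the next, $G=(V\cup M,E)$ is a finite graph with all
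degrees between $1$ and $5$, and with a cyclic order at each vertex. The
vertices in $M$ are called \emph{sources}. Each has exactly one
neighbour, which lies in $V$, and we identify a source $m$ with the dart
based at it. An edge with both endvertices in $V$ is called
\emph{inner}.

Given $\om\in\{0,1\}^E$, the \emph{strand} $\g_m$ is the sequence of
darts obtained by starting from $m\in M$, taking successors, and
stopping just before the next source dart. Its length is $|\g_m|$. The
word \emph{loop} is reserved here for orbits containing no source dart,
and $L(\om)$ is their number. The strands and loops partition the darts.

Let $I(\om)$ be the set of vertices of $V$ incident to no open edge.
These are the vertices that may be vacant. Let $J_A$ be real numbers
indexed by the non-empty connected sets $A\subseteq V$, and for
$\zeta\ge0$ put
\[
\Xi(I)=\sum_{B\subseteq I}\zeta^{|B|}\exp\Bigl(\sum_{A\subseteq B}J_A\Bigr).
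\]
Let $t_e=t$ for inner edges, and $t_e=h$ for the others. We study the
probability measure $\PP$, with expectation $\EE$, having weights
\be\label{weight}
w(\om)=n^{L(\om)}\,\Xi(I(\om))\prod_{e\in\eta(\om)}t_e .
\ee
We write $\l=n-1$, and assume for given constants $\tau\ge1$ and
$\kappa\ge0$ that
\be\label{assume}
1<n\le2,\qquad \tau^{-1}\le t\le\tau,\qquad 0<h\le1,\qquad
\max_x\sum_{A\ni x}|J_A|\le\kappa .
\ee

\begin{lem}\label{basic}
Let $\zeta\le e^{-\kappa}$ and $\beta=1/(16\tau)$.\\
{\rm(a)} There are numbers $c(A)$, indexed by connected sets, with
$|c(A)|\le(\zeta e^\kappa)^{|A|}$ and
\[
\Xi(I)=\Xi(I\sm\{x\})+\sum_{A:\,x\in A\subseteq I}c(A)\,\Xi(I\sm A),
\qquad x\in I.
\]
{\rm(b)} Closing any edge, or opening an inner edge, multiplies $w$ by
at least $2\beta$. Thus, given the other edges, any edge is closed, and
any inner edge is open, with probability at least $\beta$.
\end{lem}

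\begin{proof}
(a) Write $e^{J_{A'}}=1+(e^{J_{A'}}-1)$, and expand the exponential as a
sum over families of connected subsets of $B$. When $x\in B$, sort the
terms according to the component $A$ of $x$ in the resulting hypergraph
on $B$. The coefficient so obtained is at most
$\zeta^{|A|}\prod_{A'\subseteq A}e^{|J_{A'}|}$ in absolute value.

(b) Comparing the terms $B$ and $B\cup\{x\}$ gives
$1\le\Xi(I)/\Xi(I\sm\{x\})\le1+\zeta e^\kappa\le2$. Opening $e$ changes
$L$ by at most one and removes at most two vertices from $I$. It
therefore multiplies $w$ by a number in $[t_e/8,2t_e]$.
\end{proof}

\section{A variance inequality for strands}\label{variance}
The following inequality is uniform in the graph and in the strength $h$
of the sources.

\begin{thm}\label{varthm}
There exists $\zeta_0=\zeta_0(\tau,\kappa)\in(0,e^{-\kappa}]$ such that,
if \eqref{assume} holds and $\zeta\le\zeta_0$, then for every real
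function $F$ of a strand,
\[
\var\Bigl(\sum_{m\in M}F(\g_m)\Bigr)\le\Bigl(104+\frac1\l\Bigr)\,
\EE\sum_{m\in M}|\g_m|\,F(\g_m)^2 .
\]
\end{thm}

We obtain this from a stronger statement that is suited to induction,
and we begin with its ingredients.

A \emph{cylinder} $\sC$ is an event that prescribes the states of some
edges, called \emph{pinned}. The other edges are \emph{free}. A vertex
is \emph{secure} if it is a source or is incident to an edge pinned
open. A secure vertex does not belong to $I(\om)$ for any $\om\in\sC$.
The cylinder is \emph{admissible} if every pinned edge has a secure
endvertex. A subscript $\sC$ denotes conditioning on $\sC$.

Fix $F$ and a distinguished source $m$. Consider vectors $f=(c,y,s)$,
where $c,s\in\RR$ and $y$ is a real function on darts. Define the random
linear forms
\[
X_j(f)=\sum_{d\in\g_j}y(d)+sF(\g_j)\quad(j\in M),\qquad
R(f)=c+\sum_{j\ne m}X_j(f),
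\]
and the random quadratic form
\[
Q=R^2+2RX_m-\frac1\l\sum_{j\ne m}X_j^2 .
\]
Let $\bone=(1,0,0)$, and let $\delta_d$ be the vector with $c=s=0$ whose
$y$ is the indicator of the dart $d$. Assign to each dart of $\g_j$ the
value $F(\g_j)^2$, and to each dart of a loop the value $0$. Let $Y_e$
be the sum of the values of the two darts of $e$, and put
\[
\Gamma_\sC=104\sum_{e\text{ free}}Y_e,\qquad
H_\sC(f)=\EE_\sC\bigl[Q(f)-s^2\Gamma_\sC\bigr].
\]
Finally, let $W_\sC(f)=-H_\sC\bigl(f-\EE_\sC[R(f)]\,\bone\bigr)$.
Explicitly,
\be\label{W}
W_\sC=\frac1\l\sum_{j\ne m}\EE_\sC X_j^2+\var_\sC(X_m)
-\var_\sC\Bigl(\sum_{j\in M}X_j\Bigr)+s^2\,\EE_\sC\Gamma_\sC .
\ee
Thus $W_\sC\ge0$ means that $H_\sC\le0$ on the hyperplane
$\{\EE_\sC R=0\}$. Adding a multiple of $\delta_m$ to $f$ changes
neither $R$ nor $W_\sC$.

Let $\sC$ be admissible, and follow $\g_m$ from its start. If it ends
having met only pinned edges, we call it \emph{determined}. Otherwise,
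its first dart $d=(x,x')$ whose edge $e$ is free is called the
\emph{tip}. The vertex $x$ is secure, since either $x=m$ or the strand
reached $x$ along an edge pinned open. Therefore the cylinders
$\sC^i=\sC\cap\{\om_e=i\}$, $i=0,1$, are admissible. Write $\PP_i$ and
$\EE_i$ for conditioning on $\sC^i$, and let
\[
\sJ=\{\bar d\text{ lies on a strand other than }\g_m\},\qquad
b_i=\PP_\sC(\om_e=i),\qquad \rho_i=\PP_i(\sJ).
\]

\begin{prop}\label{ind}
There exists $\zeta_0(\tau,\kappa)\in(0,e^{-\kappa}]$ such that the
following holds for $\zeta\le\zeta_0$. For every admissible $\sC$ and
every choice of $m$, we have $W_\sC\ge0$. If $\g_m$ has a tip, then
moreover
\be\label{extra}
b_iW_{\sC^i}\le13\,W_\sC\quad(i=0,1),\qquad
\cov_\sC(\om_e,R)^2\le6\l b_1\rho_1W_\sC .
\ee
\end{prop}

Three lemmas precede the proofs. In all three, $\sC$ is admissible and
$\g_m$ has tip $d=(x,x')$. Put
\[
u=\delta_m+\l\delta_{\bar d},\qquad
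H_i(f)=\EE_i\bigl[Q(f)-s^2\Gamma_\sC\bigr],
\]
and $W_i(f)=-H_i(f-\EE_i[R(f)]\bone)$. Then
\be\label{mix}
H_\sC=b_0H_0+b_1H_1,\qquad W_i=W_{\sC^i}+104s^2\,\EE_iY_e .
\ee
Let $D=F(\g_m)+F(\g_j)$ if $\bar d\in\g_j$ with $j\ne m$, and let $D=0$
off $\sJ$. Note that $D^2\le2Y_e$.

Let $\sA$ be the family of connected sets $A\ni x'$ such that
$A\subseteq I(\om)$ for some $\om\in\sC$. No vertex of such an $A$ is
secure. By admissibility, every edge within $A$ is free. Fix a spanning
tree $T_A$ of $A$, and let $\sC_A\subseteq\sC^1$ be the cylinder in
which $e$ and $T_A$ are open and all other edges touching $A$ are
closed. On $\sC_A$, the strand $\g_m$ continues from $d$ around $T_A$.
It visits every dart based in $A$, the last being $\bar d$. We call this
sequence of darts the \emph{tour} of $A$.

The first lemma says that $H_0(u,\cdot)$ and $H_1(u,\cdot)$ are
proportional, up to errors caused by $F$ and by the vacancies.

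\begin{lem}\label{switch}
The event $\sJ$ does not depend on $\om_e$, and $H_i(u)=\l n\rho_i$.
There are numbers $\eps_A$, with
$|\eps_A|\le(2\tau e^\kappa\zeta)^{|A|}$, such that for all $f$,
\be\label{identity}
\frac{t_eb_0}{b_1}\bigl\{H_0(u,f)-\l s\EE_0D\bigr\}
=H_1(u,f)-\l s\EE_1D+\sum_{A\in\sA}\eps_A\EE_1\bigl[R(f)1_{\sC_A}\bigr].
\ee
\end{lem}

\begin{proof}
Let $\widetilde Q=Q(u,f)-\l sD$. By direct calculation,
\[
\widetilde Q=\begin{cases}
R(f)&\text{if $\bar d$ lies on a loop},\\
nR(f)&\text{if }\bar d\in\g_m,\\
n\bigl(R(f)-X_j(f)\bigr)+\l\displaystyle\sum_{d'\in\g_m\cup\g_j}y(d')
&\text{if }\bar d\in\g_j,\ j\ne m.
\end{cases}
\]
With $f=u$, this gives $Q(u)=\l n1_\sJ$.

Now change the state of $e$. In the first case, the loop through
$\bar d$ is spliced into $\g_m$, and we arrive in the second case with
one loop fewer. In the second case, the reverse occurs. The other
strands, and hence $R(f)$, are unaffected. In the third case, $\g_m$ and
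$\g_j$ exchange their tails after $d$ and $\bar d$. We remain in the
third case, with the same $L$ and $\widetilde Q$. Thus neither $\sJ$ nor
$n^L\widetilde Q$ depends on $\om_e$.

Let $\om\in\sC^0$, write $I=I(\om)$, and let $\om^e$ be obtained by
opening $e$. Since $x$ is secure, $I(\om^e)=I\sm\{x'\}$. If $x'\in I$,
then $\bar d$ lies on a loop of $\om$. By Lemma \ref{basic}(a),
\[
t_ew(\om)\widetilde Q(\om)-w(\om^e)\widetilde Q(\om^e)
=t_e\,n^{L(\om)}R(\om)\prod_{e'\in\eta(\om)}t_{e'}
\sum_{A:\,x'\in A\subseteq I}c(A)\Xi(I\sm A).
\]
For $A\in\sA$, opening $e$ and $T_A$ defines a bijection
$\om\mapsto\om^A$ from $\{\om\in\sC^0:A\subseteq I(\om)\}$ to $\sC_A$.
It splices $|A|$ loops into $\g_m$, replaces $I$ by $I\sm A$, and leaves
$R$ unchanged. The term indexed by $A$ therefore equals
$\eps_Aw(\om^A)R(\om^A)$, where $\eps_A=c(A)n^{|A|}t^{1-|A|}$. Sum over
$\om$ and divide by the total weight of $\sC^1$.
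\end{proof}

The second lemma controls the vacancy terms.

\begin{lem}\label{detour}
Suppose the conclusions of Proposition \ref{ind} hold for all admissible
cylinders with fewer free edges than $\sC$. There exists $C\ge1$,
depending only on $\tau$, such that
\[
|\EE_{\sC_A}R-\EE_1R|\le C^{|A|}\sqrt{\l\rho_1W_1},\qquad A\in\sA .
\]
\end{lem}

\begin{proof}
Let $\sB$ be the event that some strand other than $\g_m$ contains a
dart based in $A$. We show first that
\be\label{surgery}
\PP_1(\sB)\le\beta^{-5|A|}\rho_1 .
\ee
For $\om\in\sC^1\cap\sB$, choose such a strand $\g_j$, and let $g$ be
the open edge by which it first enters $A$. We have $g\ne e$, because
$d\in\g_m$. Alter the edges touching $A$ so that exactly $e$, $g$, and
$T_A$ are open. The new configuration lies in $\sC^1$. In it, $\g_j$ is
unchanged until it crosses $g$, since any other edge touching $A$ that
it met earlier was closed and remains so. It then follows the remainder
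of the tour of $A$, and reaches $\bar d$. Thus $\sJ$ occurs. We have
altered at most $5|A|$ edges and opened only inner ones, and the map is
at most $2^{5|A|}$-to-one. Now \eqref{surgery} follows from Lemma
\ref{basic}(b).

By following the tour and pinning the edge of the current tip at each
stage, we obtain admissible cylinders
$\sC^1=\sD_0\supset\sD_1\supset\dots\supset\sD_k=\sC_A$, with
$k\le5|A|$ and $\PP(\sD_{l+1}\mid\sD_l)\ge\beta$. By \eqref{extra} and
\eqref{mix}, $W_{\sD_l}\le(13/\beta)^lW_1$. The tip $d_l$ of $\sD_l$ is
based in $A$. If its edge $e_l$ is open and $\bar d_l$ lies on another
strand, that strand enters $A$. Hence the quantity `$b_1\rho_1$' of
$\sD_l$ is at most $\PP_{\sD_l}(\sB)\le\beta^{-l}\PP_1(\sB)$. By
\eqref{extra} and \eqref{surgery},
\[
|\EE_{\sD_{l+1}}R-\EE_{\sD_l}R|
\le\frac{|\cov_{\sD_l}(\om_{e_l},R)|}\beta
\le\frac1\beta\Bigl\{6\l\rho_1\beta^{-l-5|A|}(13/\beta)^lW_1\Bigr\}^{1/2}.
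\]
Sum over $l<k$.
\end{proof}

The third lemma is linear algebra.

\begin{lem}\label{linalg}
Suppose that $W_i\ge0$ and $\rho_i>0$. Then $H_i(f)\le0$ whenever
$H_i(u,f)=0$. If, more generally, $H_i(u,f)^2\le-H_i(u)H_i(f)$, then
\[
(\EE_iR(f))^2\le-6\l\rho_iH_i(f),\qquad W_i(f)\le-13H_i(f).
\]
\end{lem}

\begin{proof}
We drop the index $i$. Since $H\le0$ on a hyperplane, $H$ is not
positive definite on any two-dimensional subspace. As $H(u)>0$, the
first claim follows.

Write $f'=f-uH(u,f)/H(u)$, and let $N=-H(f)$. By assumption,
$-H(f')=N+H(u,f)^2/H(u)\le2N$. If $H(g)\ge0$, then
$-H(g')\le H(u,g)^2/H(u)$. Apply the Cauchy--Schwarz inequality to $-H$
on $\{H(u,\cdot)=0\}$ to find that
\[
|H(f,g)|\le|H(f',g')|+\frac{|H(u,f)H(u,g)|}{H(u)}
\le(\sqrt2+1)\,|H(u,g)|\sqrt{\frac N{\l n\rho}} .
\]
We use this for $g=\delta_m$ and $g=\bone$. We have
\[
H(\delta_m,f)=\EE R(f),\quad H(\delta_m)=0,\quad H(u,\delta_m)=\l\rho,
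\quad H(\bone)=1,\quad 1\le H(u,\bone)\le n .
\]
Since $(\sqrt2+1)^2<6$, it follows that $(\EE R)^2\le6\l\rho N$ and
$|\EE R\cdot H(f,\bone)|\le6N$. Finally,
$W(f)=N+2\,\EE R\cdot H(f,\bone)-(\EE R)^2\le13N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind}]
At most $25^k$ connected sets of size $k$ contain a given vertex. We may
therefore choose $\zeta_0(\tau,\kappa)\le e^{-\kappa}$ so that, with $C$
as in Lemma \ref{detour},
\be\label{small}
\sum_{A\in\sA}|\eps_A|C^{|A|}\le\tfrac1{40},\qquad \zeta\le\zeta_0 .
\ee
We use induction on the number of free edges. Let $\sC$ be admissible,
and suppose the proposition holds, for every $m$, when there are fewer
free edges. When $\g_m$ has a tip, $W_i\ge0$ by \eqref{mix}, and
$\rho_0,\rho_1$ are both positive or both zero by Lemma \ref{switch}.

\medskip\noindent
\emph{Case 1: $\g_m$ has a tip and $\rho_0,\rho_1>0$.}
The assertions are unaffected by adding multiples of $\bone$ and
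$\delta_m$ to $f$. Since $H_0(u,\delta_m)=\l\rho_0>0$, we may assume
that $\EE_\sC R(f)=0$ and that the left side of \eqref{identity}
vanishes. Then $H_i(u,f)=\mathcal E_i(f)$, where
\[
\mathcal E_0(f)=\l s\EE_0D,\qquad
\mathcal E_1(f)=\l s\EE_1D-\sum_{A\in\sA}\eps_A\EE_1\bigl[R(f)1_{\sC_A}\bigr].
\]
Both linear forms vanish at $u$, because $R(u)=0$ on $\sC_A$.

Fix $i$, and put $f'=f-uH_i(u,f)/H_i(u)$ and $N'=-H_i(f')$. By Lemma
\ref{linalg},
\[
N'\ge0,\qquad(\EE_iR(f'))^2\le6\l\rho_iN',\qquad W_i(f')\le13N'.
\]
By \eqref{mix}, $104s^2\EE_iY_e\le13N'$, so that
\[
|\l s\EE_iD|\le\l|s|\sqrt{2\rho_i\EE_iY_e}\le\tfrac12\sqrt{\l\rho_iN'} .
\]
When $i=1$, Lemma \ref{detour} and \eqref{small} bound the sum over
$\sA$, evaluated at $f'$, by
\[
\tfrac1{40}\bigl(\sqrt6+\sqrt{13}\bigr)\sqrt{\l\rho_1N'}
\le\tfrac15\sqrt{\l\rho_1N'} .
\]
For either $i$, therefore,
$H_i(u,f)^2=\mathcal E_i(f')^2\le\frac12H_i(u)N'$. It follows that
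\[
N_i:=-H_i(f)=N'-\frac{H_i(u,f)^2}{H_i(u)}\ge\tfrac12N'\ge0,
\qquad H_i(u,f)^2\le H_i(u)N_i .
\]
Hence $W_\sC(f)=-H_\sC(f)=b_0N_0+b_1N_1\ge0$. Moreover, Lemma
\ref{linalg} applies to $f$ itself. It gives
$b_iW_{\sC^i}\le13b_iN_i\le13W_\sC$, and
\[
\cov_\sC(\om_e,R)^2=b_1^2(\EE_1R)^2\le6\l b_1^2\rho_1N_1
\le6\l b_1\rho_1W_\sC .
\]

\medskip\noindent
\emph{Case 2: $\g_m$ has a tip and $\rho_0=\rho_1=0$.}
Now $D=0$. The vector $u$ lies in the hyperplane $\{\EE_iR=0\}$, on
which $H_i\le0$, and $H_i(u)=0$. Hence $H_i(u,\cdot)$ vanishes on this
hyperplane, which is to say that $H_i(u,f)=H_i(u,\bone)\,\EE_iR(f)$.
Here $H_i(u,\bone)\ge1$. Choose $c$ so that $\EE_1R(f)=0$. By Lemma
\ref{detour}, $\EE_{\sC_A}R(f)=0$ for all $A\in\sA$, and
\eqref{identity} then gives $\EE_0R(f)=0$. Thus
$\cov_\sC(\om_e,R)=0$ and $W_\sC=b_0W_0+b_1W_1$, and all the assertions
follow.

\medskip\noindent
\emph{Case 3: $\g_m$ is determined.}
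If every strand is determined, then $W_\sC\ge0$ by \eqref{W}. This
includes the start of the induction. Otherwise some $\g_{m'}$ has a tip.
Let $W'_\sC$ be the form \eqref{W} with $m'$ distinguished, so that
$W'_\sC\ge0$ by Cases 1 and 2. Since $X_m$ is constant on $\sC$, we may
add a multiple of $\delta_m$ to make it zero. By \eqref{W},
\[
W_\sC-W'_\sC=\frac1\l\,\EE_\sC X_{m'}^2-\var_\sC(X_{m'})\ge0,
\]
because $\l\le1$. This is the only essential use of the bound $n\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{varthm}]
Apply Proposition \ref{ind} with no edge pinned and $f=(0,0,1)$. The
claim follows from \eqref{W}, since
$\sum_eY_e=\sum_m|\g_m|F(\g_m)^2$.
\end{proof}

\section{Infinite-volume measures}\label{infinite}
We return to the DRC model on $\LL^2$. Let $\mathrm{diam}_0$ be the
greatest diameter of a loop containing a dart based at the origin.

\begin{thm}\label{main}
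Let $q\in(1,4]$, and let $O$ be an open set with compact closure in
$(0,1)\times(0,\oo)$. There exists $a_0<1$ such that the following hold
on the set $\sU=\{(a,p,r):a_0<a<1,\ (p,r)\in O\}$.\\
{\rm(a)} There is exactly one translation-invariant DLR measure $\phi$,
and it depends continuously on $(a,p,r)$.\\
{\rm(b)} The pressure is continuously differentiable.\\
{\rm(c)} Suppose that a point of $\sU$ lies on the boundary of the set
on which $\phi$ has an infinite open cluster. Then
$\phi(\mathrm{diam}_0^2)$ is unbounded in every neighbourhood of that
point.
\end{thm}

Put $n=\sqrt q$ and $t=v/n$. Choose $\tau$ and $\kappa$ so that
$\tau^{-1}\le t\le\tau$ and $4|\log r|+1\le\kappa$ on $O$. Then choose
$a_0$ so that $\zeta\le\zeta_0(\tau,\kappa)$ on $\sU$. Parameters are
taken in $\sU$ for the rest of the section.

We shall apply Theorem \ref{varthm} to perturbations of $\phi_\La$. Let
$d_x$ be the dart pointing north from $x$, and $\ell_x$ the loop
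containing it. Let $j_\ell$ be the number of occupied $x$ with
$d_x\in\ell$. For a local function $f$, let $f_\La$ be the sum of those
translates of $f$ that are supported in $\La=\La_N$. For $0\le h\le1$,
define
\be\label{pert}
\phi_\La^{h,f}\propto e^{\Psi}\phi_\La,\qquad
\Psi=hf_\La+\sum_\ell\log\chi(j_\ell),\qquad
\chi(j)=\frac{\l+(1+h)^j}n ,
\ee
where the sum is over the loops on $\La$. With $h'=\log(1+h)$, the
derivative of $\log\chi$ at $j$ equals $h'(1+h)^j/(\l+(1+h)^j)$. In
particular it lies in $[h'/n,h']$, and
\be\label{chi}
\max\Bigl\{\frac{h'j}n,\ h'j-\log n\Bigr\}\le\log\chi(j)
\le h'j\min\Bigl\{1,\frac{(1+h)^j}n\Bigr\}.
\ee
The \emph{spatial average} of a measure on $\La$ is the law of the
configuration seen from a uniformly chosen vertex of $\La$.

Let $\sV$ be the linear span of the constants and the indicators
$1\{A\text{ is vacant}\}$, for finite connected $A\subset\ZZ^2$. A
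\emph{loop event} is an event of the form $\{\psi_0=1,\ \ell_0=\ell\}$
with $\ell$ finite. We require two lemmas.

\begin{lem}\label{limits}
{\rm(a)} A weak limit of translation-invariant DLR measures, with
parameters converging in $\sU$, is such a measure for the limiting
parameters. In particular, $\sR$ is compact.\\
{\rm(b)} Let $f$ be local, and let $h\to0$ as $N\to\oo$. Every limit
point of the spatial averages of $\phi_\La^{h,f}$ belongs to $\sR$.
\end{lem}

\begin{lem}\label{separate}
{\rm(a)} Two members of $\sR$ that agree on $\sV$ are equal.\\
{\rm(b)} Two members of $\sR$ that agree on all loop events are equal.\\
{\rm(c)} For every local $g$ and $\eps>0$, there exists $f\in\sV$ with
$|\mu(f)-\mu(g)|\le\eps$ for all $\mu\in\sR$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{limits}]
We adapt the argument for random-cluster measures; see
\cite[Section 4.4]{G}. Fix a finite set $X$. The DLR property amounts to
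the identities
\be\label{dlr}
\mu(g1_{\xi'})=\mu(g1_\xi\,\varrho).
\ee
Here $\xi,\xi'$ are configurations on the region of $X$, and $\varrho$
is the ratio of their weights. The function $g$ is local, depends only
on the states off the region, and vanishes unless these are compatible
with both $\xi$ and $\xi'$.

The approximating measures satisfy \eqref{dlr} with their own ratios,
apart from a vanishing proportion of translates in case (b). These
ratios are bounded away from $0$ and $\oo$ uniformly, since only
boundedly many loops are affected and
$-\log n\le\log\chi(j)-h'j\le0$. The limit $\mu$ is translation
invariant, so the Burton--Keane theorem applies to it. Two infinite
loops would divide the plane into three parts, each containing an
infinite open or dual cluster. Hence there is $\mu$-almost surely at
most one infinite loop.

Consider the local event that every dart of an edge touching $X$ lies
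either on a loop within $\La_k$, or on one and the same stretch of
consecutive darts within $\La_k$. Its $\mu$-probability tends to $1$ as
$k\to\oo$. On this event, replacing $\xi$ by $\xi'$ redistributes these
darts among new loops and one new stretch with the same ends. By
\eqref{euler}, $\varrho$ is there a local function, continuous in the
parameters. Also, $\Psi$ changes by at most $C_kh$, by the bound on the
derivative of $\log\chi$. We may thus pass to the limit in \eqref{dlr},
and then let $k\to\oo$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{separate}]
(a) Let $\mu\in\sR$. Consider an event that prescribes the configuration
on the region of a finite connected set $A$, with all edges leaving $A$
closed. Its weight, relative to that of the configuration in which $A$
is vacant, depends only on which neighbours of $A$ are vacant. By
\eqref{dlr}, its probability is $\mu(f)$ for some $f\in\sV$ not
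depending on $\mu$.

Let $X$ be a box, and $\partial X$ the set of its outside neighbours.
Define the \emph{type} of $x\in\partial X$ to be the pair consisting of
$\psi_x$ and the open cluster of $x$ if this cluster is finite, and to
be $\oo$ otherwise. The event that $X$ is vacant and that given vertices
of $\partial X$ have given finite types is a finite disjoint union of
events of the above kind. By summation and inclusion--exclusion, the
values of $\mu$ on $\sV$ determine the joint law of all the types on the
event that $X$ is vacant. As there is at most one infinite cluster, the
types determine which vertices of $\partial X$ are occupied and which
are connected. They therefore determine the relative weight of every
configuration on the region of $X$. By \eqref{dlr}, the law on this
region is determined.

(b) Let $\mu_1,\mu_2$ agree on loop events. For disjoint finite sets
$A,B$ with connected union, let $z(A,B)$ be the value of $\mu_1-\mu_2$
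on the event that the vertices of $A$ are occupied and isolated, and
those of $B$ are vacant. The event that $A$ is an occupied cluster whose
open edges form a given spanning tree is a translate of a loop event.
Its probability is $(v/q)^{|A|-1}$ times the probability that the
vertices of $A$ are occupied and isolated. Hence $z(A,\varnothing)=0$.

For $x\in B$, \eqref{dlr} applied at $x$ gives
\[
z(A,B)=\zeta\sum_{B'}(r-1)^{|B'|}\,
z\bigl(A\cup\{x\},(B\sm\{x\})\cup B'\bigr),
\]
where $B'$ ranges over sets of neighbours of $x$ that are disjoint from
$A$. Since $\zeta(1+|r-1|)^4\le\zeta e^{4|\log r|}\le e^{-1}$, we have
$\sup|z|\le e^{-1}\sup|z|$. Thus $z\equiv0$, and (a) applies.

(c) Suppose not. By the Hahn--Banach and Riesz theorems, some signed
measure on the compact set $\sR$ annihilates $\mu\mapsto\mu(f)$ for
every $f\in\sV$, but not $\mu\mapsto\mu(g)$. Its positive and negative
parts have equal mass. After normalization, their barycentres are
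members of $\sR$ that agree on $\sV$ and differ on $g$. This contradicts
(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) The set $\sR$ is non-empty by Lemma \ref{limits}(b). Let
$\mu_+,\mu_-\in\sR$, and let $\sL=\{\psi_0=1,\ \ell_0=\ell\}$ be a loop
event. We shall prove that $\mu_+(\sL)\le\mu_-(\sL)$. By symmetry and
Lemma \ref{separate}(b), this gives uniqueness. Continuity then follows
from Lemma \ref{limits}(a).

The plan is to perturb the model in two ways. One perturbation cancels
the preference of the sources for long loops. The other moves the system
from $\mu_-$ to $\mu_+$ across a short parameter interval, and Theorem
\ref{varthm} limits the speed at which this can happen.

\medskip\noindent
\emph{The perturbations.}
Let $0<\eps<\frac12$. For $k\le\oo$, put
\[
g_k=\frac{\psi_0}n\bigl(1+\l1\{|\ell_0|\ge k\}\bigr).
\]
For finite $k$ this function is local, and $g_k\downarrow g_\oo$. Fix
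$k<\oo$ with $\mu_\pm(g_k-g_\oo)\le\eps^2$. By Lemma \ref{separate}(c),
there exist $U,T\in\sV$ such that
\be\label{UT}
|\mu(U+g_k)|\le\eps^2,\qquad|\mu(T)-\mu(\sL)|\le\eps,\qquad\mu\in\sR .
\ee
Let $h=N^{-1/2}$. For $|s|\le\eps$, write $P_s=\phi_\La^{h,U+sT}$, and
let $\Psi_s$ be the corresponding exponent in \eqref{pert}. Pass to a
subsequence of $N$ along which the spatial averages of $P_{\pm\eps}$
converge, to $\mu_{\pm\eps}\in\sR$ say.

\medskip\noindent
\emph{The two ends of the interval.}
Let $\mu\in\sR$. Altering the vertices and edges along the boundary of
$\La$ changes weights by a factor $e^{O(N)}$, so the restriction of
$\mu$ to $\La$ is at most $e^{O(N)}\phi_\La$. By two applications of
Jensen's inequality,
\be\label{jensen}
\mu(\Psi_s)-O(N)\le\log\phi_\La(e^{\Psi_s})\le P_s(\Psi_s).
\ee
The restriction of a configuration to $\La$ has $O(N)$ loops that visit
the boundary of $\La$. These contain every $d_x$, with $x$ in the
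interior of $\La$, whose loop on $\LL^2$ is infinite. We apply the
second lower bound of \eqref{chi} to these loops and the first to the
others, and obtain
\[
\mu\Bigl(\sum_{\ell'}\log\chi(j_{\ell'})\Bigr)\ge h'|\La|\,\mu(g_\oo)-O(N).
\]
By the upper bound of \eqref{chi}, every configuration on $\La$
satisfies
\[
\sum_{\ell'}\log\chi(j_{\ell'})\le h'(1+h)^k(g_k)_\La+O(N).
\]
Divide \eqref{jensen} by $h|\La|$, which is of order $N^{3/2}$, and let
$N\to\oo$. For $s=\pm\eps$, this yields
\[
\mu(U+sT+g_\oo)\le\mu_s(U+sT+g_k).
\]
Take $\mu=\mu_+$ when $s=\eps$, and $\mu=\mu_-$ when $s=-\eps$. By
\eqref{UT} and the choice of $k$, we find that
$\mu_\eps(T)\ge\mu_+(T)-3\eps$ and $\mu_{-\eps}(T)\le\mu_-(T)+3\eps$.
Therefore
\be\label{ends}
\mu_+(\sL)-\mu_-(\sL)\le\mu_\eps(\sL)-\mu_{-\eps}(\sL)+10\eps .
\ee

\medskip\noindent
\emph{The change across the interval.}
Attach a source to each $x\in\La$, by an edge placed immediately before
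$d_x$ in the cyclic order at $x$. In the model \eqref{weight}, retain
the set $B$ appearing in $\Xi$ as the set of vacant vertices. Choose the
$J_A$ so that $\sum_{A\subseteq B}J_A$ equals
$e(B)\log r+h(U+sT)_\La$, up to a constant. Then \eqref{assume} holds
for all $|s|\le\eps$ once $N$ is large.

When we sum over the source edges, a loop $\ell'$ of $\La$ receives the
weight $n+(1+h)^{j_{\ell'}}-1=n\chi(j_{\ell'})$. By \eqref{euler} and
the choice $t=v/n$, the marginal law of the configuration on $\La$ is
exactly $P_s$. We use the same symbol for the joint law.

Let $S$ be the number of $x$, at distance greater than $|\ell|$ from the
boundary of $\La$, such that the translate of $\sL$ to $x$ occurs and
the source edge of $x$ is the only open source edge on $\ell+x$. This
happens if and only if the strand from the source of $x$ is one
particular sequence, of length at most $2|\ell|+1$. Given the translate
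of $\sL$, its conditional probability is
$h/(n\chi(j_\ell))=(1+o(1))h/n$, and is at most $h$. Hence
\be\label{signal}
P_{\pm\eps}(S)=\frac{h|\La|}n\bigl(\mu_{\pm\eps}(\sL)+o(1)\bigr),\qquad
\var_s(S)\le C_\ell\,h|\La| .
\ee
The second statement is Theorem \ref{varthm}, with
$C_\ell=(104+\l^{-1})(2|\ell|+1)$. This constant does not depend on
$\eps$, $U$, or $T$.

We have $\frac d{ds}P_s(S)=\cov_s(S,hT_\La)$. Also, for large $N$,
\[
\int_{-\eps}^\eps\var_s(hT_\La)\,ds
=h\bigl\{P_\eps(T_\La)-P_{-\eps}(T_\La)\bigr\}\le2h|\La|
\]
by \eqref{UT}. By the Cauchy--Schwarz inequality,
\[
P_\eps(S)-P_{-\eps}(S)\le
\bigl(2\eps C_\ell h|\La|\bigr)^{1/2}\bigl(2h|\La|\bigr)^{1/2}.
\]
With \eqref{ends} and \eqref{signal}, this gives
$\mu_+(\sL)-\mu_-(\sL)\le2n\sqrt{C_\ell\eps}+10\eps$. Let
$\eps\downarrow0$.

\medskip\noindent
(b) In the coordinates $(\log\zeta,\log r,\log v)$, the gradient of
$|\La|^{-1}\log Z_\La$ consists of the mean densities under $\phi_\La$
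of vacant vertices, of adjacent vacant pairs, and of open edges. By (a),
and Lemma \ref{limits}(b) with $h=0$, these converge boundedly on $\sU$
to continuous functions. The claim follows by integration.

\medskip\noindent
(c) Suppose that $\phi(\mathrm{diam}_0^2)$ is bounded near the given
point. Then all loops are finite. A loop that surrounds the origin,
leaves $\La_k$, and crosses the positive horizontal axis at a distance
in $[i,i+1)$ has diameter at least $\max\{i,k\}$. The probability that
some loop surrounds the origin and leaves $\La_k$ is therefore
$O\bigl(\sum_i\max\{i,k\}^{-2}\bigr)=O(1/k)$, uniformly near the point.

An infinite open cluster then exists if and only if the number of loops
surrounding the origin is even. The probability of this event is a
uniform limit of probabilities of local events, and so is continuous by
(a). It takes only the values $0$ and $1$, since otherwise conditioning
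on this invariant tail event would produce a second member of $\sR$. It
is thus constant near the point, a contradiction.
\end{proof}

\section{The Blume--Capel--Potts phase diagram}\label{diagram}
Consider the spin model \eqref{bcp} on $\LL^2$, with integer $q\ge2$ and
fixed $\alpha<1$. The \emph{ordered region} $\sO$ is the set of
$(K,\De)\in(0,\oo)\times\RR$ for which some translation-invariant Gibbs
state satisfies $\pi(\s_0=1)>\pi(\s_0=2)$. The \emph{phase boundary}
$\sS$ is the boundary of $\sO$. A point of $\sS$ is of \emph{first
order} if the pressure is not differentiable there, and of \emph{second
order} otherwise. It is \emph{tri-critical} if each of its
neighbourhoods contains points of $\sS$ of both kinds.

\begin{thm}\label{tri}
Let $q\in\{2,3,4\}$ and $\alpha<1$. There exist finite
$\De_-\le\De_+$ such that the following hold.\\
{\rm(a)} The pressure is continuously differentiable on
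$\{K>0,\ \De<\De_-\}$. In particular, all points of $\sS$ with
$\De<\De_-$ are of second order.\\
{\rm(b)} All points of $\sS$ with $\De>\De_+$ are of first order.\\
{\rm(c)} Whenever $\De_1<\De_-$ and $\De_2>\De_+$, some compact
connected subset of $\sS$ meets both lines $\De=\De_1$ and $\De=\De_2$.
It contains a tri-critical point.
\end{thm}

We use two classical facts. First, by Dobrushin's criterion, the Gibbs
state is unique if $K$ is small, whatever the value of $\De$. It is also
unique if $K$ lies in a given bounded set and $\De$ is large enough. See
\cite[Chapter 8]{Geo}.

Secondly, the constant configurations have energy $-\De$ or
$-4(1-\alpha)K$ per vertex. Relative to these, each edge with unequal
spins costs at least $\min\{2,1-\alpha\}K$, for all $\De$.
Pirogov--Sinai theory \cite{Z,BI} therefore provides $K_0$, and a
continuous function $\De_{\rm t}(K)=4(1-\alpha)K+O(1)$ on $[K_0,\oo)$,
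with the following property. For $K\ge K_0$, the extremal
translation-invariant Gibbs states are:
\begin{itemize}
\item[(i)] $q$ ordered states, related by permutations of the non-zero
spins, if $\De<\De_{\rm t}(K)$;
\item[(ii)] a single state, if $\De>\De_{\rm t}(K)$;
\item[(iii)] $q$ ordered states and one further state, if
$\De=\De_{\rm t}(K)$. The density of vacancies is then less than
$\frac12$ in the former, and greater than $\frac12$ in the latter.
\end{itemize}
By the variational principle \cite[Chapter 16]{Geo}, the pressure is
differentiable wherever the Gibbs state is unique, and also in cases (i)
and (ii). It is not differentiable in case (iii).

\begin{proof}[Proof of Theorem \ref{tri}]
Choose $K_1>0$ so that the Gibbs state is unique for $K\le2K_1$.

(a) By Theorem \ref{main}(b) and \eqref{param}, there exists $\De_-$
such that the pressure is differentiable when $K_1\le K\le K_0+1$ and
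$\De<\De_-$. We decrease $\De_-$ if necessary so that
$\De_-<\inf\De_{\rm t}$. The remaining values of $K$ are then covered by
the two facts above. A differentiable convex function is continuously
differentiable.

(b) Choose $\De_+\ge\De_-$ so that the Gibbs state is unique when
$K\le K_0+1$ and $\De>\De_+$. A point of $\sS$ with $\De>\De_+$ then has
$K>K_0$, and hence $\De=\De_{\rm t}(K)$.

(c) Choose $K_2>K_0$ with $\De_{\rm t}(K_2)>\De_2$. In the rectangle
$[K_1,K_2]\times[\De_1,\De_2]$, the side $K=K_2$ lies in $\sO$, and the
side $K=K_1$ is disjoint from $\sO$. The closed set $\sS$ therefore
meets every path between these sides. By planar topology, its
intersection with the rectangle has a component joining the other two
sides. By (a) and (b), this component contains points of both orders.
Since it is connected, the closures of the two sets of points intersect.
\end{proof}

Several questions remain. The bound $q\le4$ is the predicted one, since
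the undiluted transition is already of first order when $q>4$, but our
value of $a_0$ is very close to $1$. Theorem \ref{tri} does not show
that the order changes only once, and this is not known on $\LL^2$ even
for $q=2$. Nor does it distinguish a tri-critical point in the above
sense from a critical end point. Finally, we have not shown that the
magnetization vanishes at the second-order points. For positively
associated measures, such a conclusion may be approached from Theorem
\ref{main}(a) through the crossing theory of \cite{DT,GKP}. A different
argument seems to be needed for the three- and four-state models with
$\alpha=\frac12$.

\end{document}
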